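\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem*{cond}{Condition $(*)$}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Qe}{\overline{\mathbb Q}_\ell}
\newcommand{\mb}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Uch}{\mathrm{Uch}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\bl}{\mathrm{bl}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\tG}{\widetilde G}
\newcommand{\tbG}{\widetilde{\mathbf G}}
\newcommand{\hA}{\widehat A}

\begin{document}

\title{Dade's conjecture for groups of Lie type at good primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
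\subjclass[2020]{20C20, 20C33}
\maketitle

\begin{abstract}
Let $G$ be the quasi-simple group of rational points of a simple, simply connected group over $\F_q$. We prove Dade's conjecture, with Uno's refinement, for all $\ell$-blocks of $G$. Here $\ell$ is any odd good prime not dividing $q\,|Z(G)|$, with $\ell\neq3$ for ${}^3D_4$.

Outside types $A$ and $D$ we also prove Sp\"ath's Character Triple Conjecture for these blocks. In types $A$ and $D$ we prove it for the blocks that contain a character fixed by the diagonal automorphisms. The method is to regard the local subgroups as disconnected reductive groups, and to describe their representations by endoscopy.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $G$ be a finite group and $\ell$ a prime with $O_\ell(G)=1$. An $\ell$-chain is a chain $\sigma=(1=Q_0<\dots<Q_n)$ of elementary abelian $\ell$-subgroups of $G$. It has length $|\sigma|=n$ and stabilizer $G_\sigma$. For an irreducible character $\theta$ of a finite group $Y$ we put $c(\theta)=|Y|/\theta(1)$. Given an $\ell$-block $B$ of $G$, let $k(\sigma,B,d,r)$ count the $\theta\in\Irr(G_\sigma)$ with
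\[
\bl(\theta)^G=B,\qquad c(\theta)_\ell=\ell^d,\qquad c(\theta)_{\ell'}\equiv\pm r \pmod \ell .
\]
The conjecture of Dade \cite{Dad}, as refined by Uno \cite{Uno}, predicts that
\begin{equation}\label{eq:1}
\sum\nolimits_{\sigma/G}(-1)^{|\sigma|}\,k(\sigma,B,d,r)=0
\end{equation}
whenever $B$ has positive defect. Dade's own form is obtained by forgetting $r$. The other customary kinds of chains give the same sum \cite{KnRo}.

Dade designed his conjectures to contain both the McKay conjecture and Alperin's weight conjecture. The first of these is now a theorem \cite{CS5}, and a proof of the numerical blockwise form of the second was announced recently \cite{OAI}. Neither yields \eqref{eq:1}, which concerns every block and every defect separately. Sp\"ath \cite{Spa1} reduced Dade's projective conjecture to a stronger statement for quasi-simple groups, the Character Triple Conjecture. It asks for an equivariant bijection between the positive and negative terms of Dade's sum, which respects Clifford theory and block induction in overgroups of $G$.

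For groups of Lie type in non-defining characteristic, An \cite{An} proved Dade's conjecture for the general linear and unitary groups, and several families of small rank have been treated by calculation. Brou\'e, Fong and Srinivasan (unpublished, see \cite{Ros1}) replaced $\ell$-chains by chains of $e$-split Levi subgroups, for large $\ell$. The work closest to ours is that of Rossi. He extended this replacement to good primes \cite{Ros3}. He showed that the resulting conjecture follows from a parametrization of $e$-Harish-Chandra series with good Clifford-theoretic properties \cite{Ros1}, and he proved its analogue for unipotent characters \cite{Ros2}. As far as we know, \eqref{eq:1} has remained open for general blocks of the symplectic and spin groups and of the groups of type $E$.\\

We work under the following assumptions.

\begin{cond}
$\mb G$ is a simple, simply connected group over $\overline{\F}_p$ with a Frobenius endomorphism $F$ relative to $\F_q$, and $G=\mb G^F$ is quasi-simple. The prime $\ell$ is odd, good for $\mb G$ and does not divide $q\,|Z(G)|$. If $G={}^3D_4(q)$, then $\ell\ne3$.
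\end{cond}

Outside type $A$ this allows every prime $\ell\geq7$ different from $p$. In types $B$, $C$, $D$, ${}^2D$ it allows every odd $\ell\neq p$. There is no restriction on $q$ or on the defect groups.

\begin{thmintro}\label{thm:A} \textup{(see Theorem \ref{thm:dade})}\\
Under Condition $(*)$, the equality \eqref{eq:1} holds for every $\ell$-block $B$ of $G$ of positive defect and all $d,r$.
\end{thmintro}

Since $Z(G)$ is an $\ell'$-group, this includes Dade's ordinary and projective conjectures for all central quotients of $G$.

\begin{thmintro}\label{thm:B} \textup{(see Theorem \ref{thm:ctc})}\\
Assume Condition $(*)$ and let $B$ be an $\ell$-block of $G$ of positive defect. Suppose that
\begin{enumerate}[\textup{(}i\textup{)}]
\item $\mb G$ is not of type $A$ or $D$, or
\item some character in $B$ is fixed by all diagonal automorphisms.
\end{enumerate}
Then the Character Triple Conjecture holds for $B$, with respect to every finite group that contains $G$ as a normal subgroup.
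\end{thmintro}

Case (ii) covers all unipotent blocks, and all blocks when $Z(G)=1$. We do not prove the Character Triple Conjecture for the other blocks in types $A$ and $D$. The obstacle is identified at the end of Section \ref{sec:3}. We also do not treat the primes excluded by Condition $(*)$, or the Suzuki and Ree groups.\\

The starting point of the proof is an idea of Solleveld \cite{Sol}, which builds on Lusztig--Yun \cite{LuYu}. The Jordan decomposition should be made equivariant on the level of categories. Passing to equivariant objects then describes the representations of a disconnected reductive group in terms of an endoscopic group. The stabilizer of a chain of Levi subgroups is such a disconnected group, so this principle applies to every term of \eqref{eq:1}.

We need it for a group $\hA$ that also contains field automorphisms and multiplications by linear characters. These lie outside the scope of \cite{Sol}, so we determine the equivariant structure directly. As in \cite{Sol}, it is twisted by a character of a torus, evaluated on the Tits extension of a relative Weyl group. For arbitrary disconnected groups this twist cannot be removed, as an example in \cite{Sol} shows. For normalizers of Levi subgroups it can. Let $\mb G\subset\tbG$ be the regular embedding from Section \ref{sec:1}.

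\begin{thmintro}\label{thm:C} \textup{(see Lemma \ref{lem:equiv} and Theorem \ref{thm:ext})}\\
Let $\mb L$ be an $F$-stable Levi subgroup of $\tbG$. Fix a Lusztig series of $\mb L^F$, with endoscopic group $\mb H$. There is a Jordan decomposition between this series and the unipotent characters of $\mb H^F$, which is equivariant for the stabilizer of the series in $N_{\hA}(\mb L)$. Every character in the series extends to its own stabilizer.
\end{thmintro}

Extension results of this kind were obtained earlier for particular Levi subgroups, type by type, see for instance \cite{BrSp,CS2}. Our argument combines the global condition $A(\infty)$ of Cabanes and Sp\"ath with the reduction of the Tits cocycle to rank one, which goes back to Langlands and Shelstad \cite{LaSh}.

In Section \ref{sec:2} we deduce a parametrization of the kind proposed by Rossi. In Section \ref{sec:3} we use it to cancel the terms of \eqref{eq:1}, following the pattern of \cite{Ros1}. The passage from $\tbG^F$ to $G$ is carried out in Appendix \ref{sec:A}. The proofs depend on one preprint, \cite{Ete}, which is used only in Lemma \ref{lem:blocks}.

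\numberwithin{equation}{section}

\section{Endoscopy for normalizers of Levi subgroups}\label{sec:1}

All representations are over $\Qe$. We fix a pinning of $\mb G$, with maximal torus $\mb T$, root system $\Phi$ and Weyl group $W$. We may assume that $F=F_p^f\tau$, where $F_p$ is the split Frobenius map and $\tau$ is a graph automorphism.

Consider the group of abstract automorphisms of $\mb G$ generated by $F_p$, the graph automorphisms and, when it exists, the special isogeny. Let $\mc E$ be the centralizer of $F$ in this group, and put $E=E(G)=\mc E/\langle F\rangle$. The group $E$ is cyclic, unless $G$ is split of type $A$, $D$ or $E_6$. In those cases it is the direct product of $\langle F_p\rangle$ and a subgroup of $S_3$. If a semisimple group is simply connected or adjoint, its group of rational points is a product of groups of simple type. We then write $E(\cdot)$ for the corresponding product of wreath products.

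We take $\tbG=\mb G\rtimes\mb T_{\ad}$. Its centre is connected, and $\mc E$ acts on it. The group $A=\tG\rtimes E$, with $\tG=\tbG^F$, induces all automorphisms of $G$. We have $C_A(G)=Z(\tG)$ and $|\tG:GZ(\tG)|=|Z(G)|$. By a Levi subgroup we mean an $F$-stable Levi subgroup $\mb L$ of $\tbG$, and we write $L=\mb L^F$. Its centre is connected and its derived group is simply connected.

Put $\Lambda=\Irr(\tG/G)$ and let $\mathbb U\subset\Qe^\times$ be the group of $|\Lambda|$-th roots of unity. For $Y\leq\tG$ we write $\widehat Y=\mathbb U\times Y$. We identify $\Irr(Y)$ with the set of irreducible characters of $\widehat Y$ that are tautological on $\mathbb U$. Let $z\in\Lambda$ act on $\mathbb U\times\tG$ by $(u,g)\mapsto(uz(g),g)$, and form
\[
\hA=(\mathbb U\times\tG)\rtimes(\Lambda\rtimes E).
\]
In this way multiplication by linear characters becomes conjugation in a finite group. On $F$-stable subgroups of $\tbG$, the group $\hA$ acts through its quotient $A$.

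\subsection{Series and endoscopic groups} \

The group $\mc W=\Lambda\rtimes(W\rtimes\mc E)$ acts on the rank one character sheaves on $\widetilde{\mb T}=\mb T\times\mb T_\ad$, with $\Lambda$ acting by tensor products. Up to conjugacy, a Levi subgroup $\mb L$ is given by a coset $W_L\phi\subset WF$, where $W_L$ is a parabolic subgroup normalized by $\phi$. By Lang's theorem
\begin{equation}\label{eq:norm}
N_{\hA}(\mb L)/\widehat L\cong N_{\mc W}(W_L\phi)/W_L\langle\phi\rangle .
\end{equation}
A Lusztig series $\Irr_{\mc L}(L)$ is given by a $\phi$-stable orbit $W_L\mc L$. We choose $\phi$ in its coset so that it fixes $\mc L$.

The endoscopic group $\mb H$ has maximal torus $\widetilde{\mb T}$. Its roots are the roots $\alpha$ of $\mb L$ for which $(\alpha^\vee)^*\mc L$ is trivial. Since $Z(\mb L)$ is connected, its Weyl group $W_H$ is the stabilizer of $\mc L$ in $W_L$. The coset $W_H\phi$ gives $\mb H$ a rational structure, with group of points $H$. The stabilizer of the series in \eqref{eq:norm} is
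\[
\Theta=N_{\mc W}(W_L\phi)_{\mc L}\,/\,W_H\langle\phi\rangle .
\]
By the isogeny theorem there is a homomorphism $\Theta\to E(H_\ad)$. Hence $\Theta$ acts on the set $\Uch(H)$ of unipotent characters.

A \emph{Jordan bijection} is a bijection $J:\Uch(H)\to\Irr_{\mc L}(L)$ such that, for one sign $\varepsilon$, the Deligne--Lusztig characters satisfy
\[
\langle J\psi,R^L_{\phi'}(\mc L)\rangle=\varepsilon\langle\psi,R^H_{\phi'}(1)\rangle\qquad\text{for all }\phi'\in W_H\phi .
\]
Such bijections exist by Lusztig's work, and $J\psi(1)=|L:H|_{p'}\,\psi(1)$, see \cite[\S 2.6]{GeMa}. If $\mb H$ has the same roots as $\tbG$, then $\mc L$ defines a linear character $\chi_{\mc L}$ of $\tG$. In that case we always take $J\psi=\psi\otimes\chi_{\mc L}$, which is clearly $\Theta$-equivariant.

\begin{lem}\label{lem:equiv}
In all other cases, every Jordan bijection is $\Theta$-equivariant.
\end{lem}
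\begin{proof}
Suppose that all simple factors of $\mb H$ have type $A$, $B$, $C$ or $D$. Then a unipotent character is determined by its multiplicities in the Deligne--Lusztig characters, see \cite[\S 6]{DiMi} and \cite[\S 4.4--4.5]{GeMa}. (This passes from the factors to their product, because within a family the multiplicities in the almost characters have constant absolute value.) So $J$ is unique, and hence equivariant.

Otherwise $\mb H$ has type $E_6$, $E_6A_1$, $E_6A_2$, $E_7$ or $E_7A_1$. Then $\Theta$ acts trivially on $\Uch(H)$ \cite[Theorem 2.5]{Mal2}. The Jordan decomposition of \cite[Theorem 7.1]{DiMi} commutes with multiplication by linear characters, and with automorphisms \cite[Theorem 3.1]{CS1}. Hence $\Theta$ also acts trivially on $\Irr_{\mc L}(L)$.
\end{proof}

\subsection{The equivariant structure} \

For $c=v\epsilon\in W\rtimes\mc E$ put $\dot c=\dot v\epsilon$, where $\dot v\in\mb G$ is the Tits lift of $v$. After conjugation by an element of $\mb G$ we may assume that $\mb L$ is standard, with set of simple roots $I$, and that the Frobenius map is $\dot\phi$ with $\phi(I)=I$. Then $A$ is identified with $C_{\tbG\rtimes\mc E}(\dot\phi)/\langle\dot\phi\rangle$.

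Let $\mc C$ consist of the elements of $W\rtimes\mc E$ that stabilize $I$ and commute with $\phi$. The group \eqref{eq:norm} is $\Lambda\rtimes\mc C/\langle\phi\rangle$. For $c\in\mc C$, the lift $\dot c$ preserves the pinning of $\mb L$ \cite[9.3.5]{Spr}. By \cite[Lemma 2.1.A]{LaSh}, the product $\dot c_1\dot c_2$ is the lift of $c_1c_2$ multiplied on the left by
\[
t(c_1,c_2)=\prod\alpha^\vee(-1),\qquad\text{over the roots with }\alpha>0,\; c_1^{-1}\alpha<0,\; (c_1c_2)^{-1}\alpha>0 .
\]
Only roots outside $\mb L$ occur here. Let $\Sigma$ be the set of $W_L$-orbits of such roots. Every $\beta\in\Sigma$ consists of roots of one sign and one length, and $\beta^\vee=\sum_{\alpha\in\beta}\alpha^\vee$ is a cocharacter of $Z(\mb L)\cap\mb G$. We have $c(\beta^\vee(x))=(c\beta)^\vee(x^{p^n})$ for an integer $n=n(c,\beta)$. The same rule defines an action of $\mc C$ on the torus
\[
\mb D=\{(x_\beta)\in(\overline{\F}_p^{\times})^\Sigma : x_{-\beta}=x_\beta^{-1}\},
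\]
and the map
\[
\pi:\mb D\to Z(\mb L)\cap\mb G,\qquad x\mapsto\prod\nolimits_{\beta>0}\beta^\vee(x_\beta)
\]
is equivariant. Reading the formula for $t$ with $\Sigma$ in place of $\Phi$ gives a 2-cocycle with values in $\mb D$ that lifts $t$ \cite[Lemma 2.1.B]{LaSh}. Let $\mc X$ be the extension of $\mc C$ by $\mb D$ that it defines. By Lang's theorem
\[
\Xi=C_{\mc X}(\dot\phi)/\langle\dot\phi\rangle
\]
is an extension of $\mc C/\langle\phi\rangle$ by $\mb D^\phi$. The map $\pi$ extends to a homomorphism $\Xi\to N_{GE}(\mb L)$.

\begin{lem}\label{lem:tits}
Every character $\omega$ of $\mb D^\phi$ extends to its stabilizer in $\Xi$.
\end{lem}
\begin{proof}
We must show that $\omega_*[\Xi]$ vanishes in $H^2(\mc C_\omega/\langle\phi\rangle,\Qe^\times)$. By Lang's theorem $H^i(\langle\phi\rangle,\mb D)=0$ for $i>0$. Hence inflation is an isomorphism
\begin{equation}\label{eq:inf}
H^2(\mc C_\omega/\langle\phi\rangle,\mb D^\phi)\to H^2(\mc C_\omega,\mb D),
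\end{equation}
and it sends $[\Xi]$ to $[\mc X]$.

The $\mc C_\omega$-module $\mb D$ is a direct sum of induced modules, one for each orbit of pairs $\{\pm\beta\}$. Let $\mc D\leq\mc C_\omega$ be the stabilizer of such a pair. It acts on the coordinate $x_\beta$ by $x\mapsto x^{\pm p^n}$, through a homomorphism $(s,n):\mc D\to\{\pm1\}\times\Z$. Let $\varphi$ be the first positive power of $\phi$ in $\mc D$. The corresponding summand of $\mb D^\phi$ is induced from the module $(\overline{\F}_p^{\times})^\varphi$ for $\mc D/\langle\varphi\rangle$. By Shapiro's lemma, $\omega_*[\Xi]$ is a sum of corestrictions of classes $\omega_*[\Xi_\beta]$. Here $[\Xi_\beta]$ is the class of $\mc D/\langle\varphi\rangle$ obtained from $[\Xi]$ by restriction and projection to $x_\beta$.

The map \eqref{eq:inf} commutes with restriction and projection. So, under the analogous isomorphism for $\mc D$, the class $[\Xi_\beta]$ corresponds to the cocycle
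\[
t_\beta(c_1,c_2)=\begin{cases}-1& s(c_1)=s(c_2)=-1,\\ 1&\text{otherwise.}\end{cases}
\]
If $s(\varphi)=1$, then $t_\beta$ itself descends to $\mc D/\langle\varphi\rangle$, and $\omega\circ t_\beta$ is inflated from $s(\mc D)$. Suppose that $s(\varphi)=-1$. Both $t_\beta$ and the action factor through $(s,n)$. Hence $\omega_*[\Xi_\beta]$ is inflated from a subgroup of $(\{\pm1\}\times\Z)/\langle(-1,n(\varphi))\rangle\cong\Z/2n(\varphi)\Z$. In both cases the class comes from a cyclic group, so it vanishes.
\end{proof}

We need two results on a simple, simply connected group $\mb K$ with a Frobenius map. The second one is the condition $A(\infty)$.
\begin{itemize}
\item Restriction of irreducible characters along a regular embedding is multiplicity free \cite{Lus}. This holds for every connected reductive group.
\item The orbits of the diagonal automorphisms on $\Irr(K)$ have an $E(K)$-stable set of representatives, each of which extends to its stabilizer in $K\rtimes E(K)$. This is \cite[Theorem A]{Spa2}, which completes \cite{CS2,CS3,CS4}.
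\end{itemize}
By tensor induction, $A(\infty)$ passes to all simply connected semisimple groups.

\begin{thm}\label{thm:ext}
Every $\lambda\in\Irr(L)$ extends from $\widehat L$ to its stabilizer in $N_{\hA}(\mb L)$.
\end{thm}
\begin{proof}
Let $(\rho,V)$ afford $\lambda$, and let $S$ be the stabilizer of $\lambda$ in $\Lambda\rtimes\Xi$. Then $N_{\hA}(\mb L)_\lambda$ is the quotient of $\widehat L\rtimes S$ in which $\mb D^\phi\leq S$ is identified with its image under $\pi$.

Put $L_0=[\mb L,\mb L]^F$. The group $\Lambda$ centralizes $L_0$, so $S$ acts on $L_0$ through $E(L_0)$. The constituents of $\lambda|_{L_0}$ form one orbit of the diagonal automorphisms. Let $U\subset V$ afford the representative given by $A(\infty)$. It is $S$-stable, and we obtain an action of $S$ on $U$ that factors through $E(L_0)$.

For $s\in S$, the operators $f$ on $V$ with $f\rho(l)f^{-1}=\rho(sls^{-1})$ for all $l\in\widehat L$ differ only by scalars. They preserve $U$, because $U$ has multiplicity one. Let $f_s$ be the one that restricts to the given action on $U$. Then $s\mapsto f_s$ is a homomorphism, trivial on $\mb D^\phi$.

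The group $\mb D^\phi$ acts on $V$ through $\rho\circ\pi$, by a character $\omega$. Since $\Lambda$ is trivial on $\pi(\mb D^\phi)\leq G$, the image of $S$ in $\Xi$ fixes $\omega$. Let $\hat\omega$ be an extension from Lemma \ref{lem:tits}, pulled back to $S$. Then $\rho$ and $s\mapsto\hat\omega(s)f_s$ agree on $\mb D^\phi$. Together they define the required representation.
\end{proof}

Consequently, for $L\leq Y\leq N_{\tG}(\mb L)$, the irreducible characters of $Y$ over $\Irr_{\mc L}(L)$ are parametrized by the orbits of pairs $(\psi,\rho)$. Here $\psi\in\Uch(H)$, and $\rho$ is an irreducible character of the stabilizer of $\psi$ in $Y/L\cap\Theta$. This is the Jordan decomposition for disconnected groups that we shall use.

\section{Split Levi subgroups and cuspidal pairs}\label{sec:2}

Let $\zeta\in\Z_\ell$ be the root of unity with $\zeta q\equiv1\pmod\ell$, and let $e$ be its order. We write $\mb S_e$ for the Sylow $\Phi_e$-subtorus of a torus $\mb S$. A Levi subgroup $\mb L$ is $e$-split if it is the centralizer of $Z^\circ(\mb L)_e$.

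\subsection{From $\ell$-chains to Levi subgroups} \

This paragraph is an equivariant version of an argument from \cite{Ros3}. Put $X=X_*(\mb T)\otimes\Z_\ell$. For $\phi\in WF$, the automorphism $\bar\phi=q^{-1}\phi$ of $X$ has finite order. The $\ell$-torsion of $\mb T^\phi$ is the $\zeta$-eigenspace of $\bar\phi$ on $X/\ell X$.

\begin{lem}\label{lem:lift}
Let $W'\leq W$. Every $W'$-fixed $x\in X/\ell X$ with $\bar\phi x=\zeta x$ lifts to an element of $X$ with the same two properties.
\end{lem}
\begin{proof}
We may assume $x\neq0$. The finite group $\langle W',\bar\phi\rangle$ acts on $x$ by a character, which lifts to $\Z_\ell^\times$. Fixed points of $\ell$-permutation modules lift. So it suffices that a Sylow $\ell$-subgroup of $W\langle\tau\rangle$ permutes a basis of $X$. By Condition $(*)$ this subgroup lies in $W$. In types $B$, $C$, $D$ the standard basis will do.

In the exceptional types the Sylow subgroup is trivial, or $\mb G$ has type $E$ and it is generated by a Coxeter element $c$ of a parabolic subgroup of type $A_{\ell-1}$. The indecomposable $\Z_\ell\langle c\rangle$-lattices are the trivial, the regular and the cyclotomic one. If the last were a summand of $X$, then $X$ would be the orthogonal sum of $X^c$ and the root lattice $A_{\ell-1}\otimes\Z_\ell$. That is impossible, because $X$ is unimodular and $A_{\ell-1}$ has discriminant $\ell$.

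In type $A_{n-1}$ we first lift $x$ to $\Z_\ell^n\supset X$. On $\Z_\ell^n/X$ the map $\bar\phi$ acts by $\pm1$. If $\zeta$ differs from this sign, the lift lies in $X$. Otherwise $\ell\nmid n$ by Condition $(*)$, and $X$ is a direct summand of $\Z_\ell^n$.
\end{proof}

For a Levi subgroup $\mb L$, let $Q_L$ be the $\ell$-torsion subgroup of $(Z(\mb L)\cap\mb G)^F$.

\begin{lem}\label{lem:closure}
The centralizer in $\tbG$ of an elementary abelian $\ell$-subgroup of $G$ is an $e$-split Levi subgroup. Every $e$-split Levi subgroup $\mb L$ equals $C_{\tbG}(Q_L)$.
\end{lem}
\begin{proof}
For any Levi subgroup, $Q_L$ consists of the $W_L$-fixed $\zeta$-eigenvectors in $X/\ell X$. By Lemma \ref{lem:lift} it lies in $Z(\mb L)_e$, and its rank determines $\dim Z(\mb L)_e$.

Let $Q\leq G$ be elementary abelian. As $\ell$ is good and $\mb G$ is simply connected, $\mb L=C_{\tbG}(Q)$ is a Levi subgroup \cite[Proposition 13.16]{CE3}. It is $e$-split because $Q\leq Q_L\leq Z(\mb L)_e$.

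Now let $\mb L$ be $e$-split and put $\mb L'=C_{\tbG}(Q_L)\geq\mb L$. Then $Q_{L'}=Q_L$, so $Z(\mb L')_e=Z(\mb L)_e$. Both groups are $e$-split, so $\mb L'=\mb L$.
\end{proof}

Thus $Q\mapsto\overline Q=Q_{C_{\tbG}(Q)}$ is an $A$-equivariant closure operation on elementary abelian $\ell$-subgroups, with $\overline 1=1$. The $\ell$-chains with only closed terms correspond to the \emph{Levi chains}
\[
\sigma=(\tbG=\mb L_0>\mb L_1>\dots>\mb L_n)
\]
of $e$-split Levi subgroups. Corresponding chains have the same length and the same stabilizer.

In any other $\ell$-chain, take the largest term $Q$ that is not closed, and insert or delete $\overline Q$. This is an $A$-equivariant involution. It changes the parity of the length and preserves the stabilizers in $A$. Hence it suffices to prove Theorems \ref{thm:A} and \ref{thm:B} with Levi chains.

\subsection{Blocks} \

Let $\mb L$ be $e$-split, and let $\mc L$ and $\mb H$ be as in Section \ref{sec:1}. An $e$-split Levi subgroup $\mb M_H$ of $\mb H$ is given by a coset $W_{M_H}\phi'\subset W_H\phi$. Let $W_M$ be the pointwise stabilizer in $W_L$ of the $W_{M_H}$-fixed $\zeta$-eigenvectors of $\bar\phi'$. The coset $W_M\phi'$ defines an $e$-split Levi subgroup $\mb M\leq\mb L$. Its endoscopic group for $\mc L$ is $\mb M_H$, and
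\begin{equation}\label{eq:centre}
Z(\mb M)_e=Z^\circ(\mb M_H)_e .
\end{equation}
Each of the cosets $W_M\phi'$ and $W_{M_H}\phi'=W_M\phi'\cap W_H\phi$ determines the other.

We use the following consequence of the main theorem on Jordan decomposition in \cite{Ete}, parts (iii) and (vi)--(viii). Let $\mb K$ be a group with connected centre, and let a series with endoscopic group $\mb H$ be given. There is a Jordan bijection $J_K$ with the following property. For every Levi subgroup $\mb K'$ of $\mb K$ with a series inside the given one, with endoscopic group $\mb H'$, there are a Jordan bijection $J_{K'}$ and a parabolic subgroup such that
\begin{equation}\label{eq:comm}
\langle R_{K'}^K J_{K'}\mu,\,J_K\psi\rangle=\pm\langle R_{H'}^H\mu,\psi\rangle\qquad\text{for all }\mu\in\Uch(H'),\ \psi\in\Uch(H).
\end{equation}
For groups of classical type this was known before, see \cite[\S 4.7]{GeMa}. For $\mb H$ with the same roots as $\tbG$, it holds for the bijections given by $\otimes\,\chi_{\mc L}$.

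The proof of the next lemma follows Cabanes--Enguehard \cite{CE2} and Rossi \cite{Ros1}.

\begin{lem}\label{lem:blocks}
One can choose the Jordan bijection $J_L$, and a Jordan bijection $J_M$ for each $\mb M_H$, such that $\bl(J_M\mu)^L=\bl(J_L\psi)$ whenever $\psi$ occurs in $R_{M_H}^H\mu$.
\end{lem}
\begin{proof}
Call a Levi subgroup \emph{$\ell$-split} if it is the centralizer of the Sylow $\ell$-subgroup of the rational points of its centre. By \cite[Proposition 13.19]{CE3}, these are the centralizers of the tori whose polynomial order is a product of factors $\Phi_{e\ell^i}$. The same holds in the dual group, so the notion is preserved by duality. Block induction between $\ell$-split Levi subgroups is given by Brauer homomorphisms, and hence it is transitive.

Let $\Irr^{\ell'}(K)$ be the union of the series with parameter of order prime to $\ell$, and let $d^x$ denote the generalized decomposition maps. By \cite{GeHi}, $d^1$ sends $\Irr^{\ell'}(K)$ to a basis of the class functions on the $\ell'$-elements of $K$.

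\emph{Claim.} Let $\mb K'\leq\mb K$ be $\ell$-split and $\kappa\in\Irr^{\ell'}(K')$. Then every constituent $\chi$ of $R_{K'}^K\kappa$ lies in $\bl(\kappa)^K$.

We use induction on $\dim\mb K$, and may assume $\mb K'\neq\mb K$. Choose an $\ell$-element $x\in Z(\mb K')^F$ such that the $\ell$-split Levi subgroup $\mb K_1=C_{\mb K}(x)$ is proper. The constituents of ${}^*R_{K'}^K\chi$ lie in $\Irr^{\ell'}(K')$, so they have $x$ in their kernel. With \cite[Theorem 21.4]{CE3} we get
\[
d^1\,{}^*R_{K'}^K\chi=d^x\,{}^*R_{K'}^K\chi={}^*R_{K'}^{K_1}d^x\chi .
\]
By Brauer's second main theorem, $d^x\chi$ is a linear combination of functions $d^1\chi_1$ with $\chi_1\in\Irr^{\ell'}(K_1)$ and $\bl(\chi_1)^K=\bl(\chi)$. By linear independence, $\kappa$ occurs in ${}^*R_{K'}^{K_1}\chi_1$ for one such $\chi_1$. By induction $\bl(\kappa)^{K_1}=\bl(\chi_1)$, and the claim follows.

Now write $\mc L=\mc L'\otimes\mc L''$, where $\mc L'$ has order prime to $\ell$ and $\mc L''$ has $\ell$-power order. Let $\mb L_1\leq\mb L$ and $\mb M_1\leq\mb M$ be dual to the centralizers of $\mc L''$. They are $\ell$-split, and their endoscopic groups for $\mc L'$ are $\mb H$ and $\mb M_H$. The sheaf $\mc L''$ gives a linear character $\hat t$ of $L_1$ of $\ell$-power order.

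Take $J_{L_1}$ and $J_{M_1}$ as in \eqref{eq:comm}. By \cite[Theorem 3.3.22]{GeMa},
\[
J_L\psi=\pm R_{L_1}^L(\hat t\,J_{L_1}\psi),\qquad J_M\mu=\pm R_{M_1}^M(\hat t\,J_{M_1}\mu)
\]
define Jordan bijections. We have $d^1J_L\psi=\pm d^1R_{L_1}^LJ_{L_1}\psi$, and this function is nonzero. So the claim gives $\bl(J_L\psi)=\bl(J_{L_1}\psi)^L$, and likewise $\bl(J_M\mu)=\bl(J_{M_1}\mu)^M$. By the claim and \eqref{eq:comm}, also $\bl(J_{M_1}\mu)^{L_1}=\bl(J_{L_1}\psi)$. Transitivity finishes the proof.
\end{proof}

\subsection{Cuspidal pairs} \

We recall the unipotent theory. For a unipotent $e$-cuspidal pair $(\mb M_H,\mu)$ of $\mb H$, put $\Omega=N_H(\mb M_H,\mu)/M_H$. For nonzero rational numbers we write $a\sim b$ if $a/b\in\pm1+\ell\Z_\ell$.

\begin{enumerate}[(U1)]
\item The sets of constituents of the $R_{M_H}^H\mu$ partition $\Uch(H)$, as $(\mb M_H,\mu)$ runs over the $H$-classes of $e$-cuspidal pairs. Each set is parametrized by a bijection $\nu\mapsto\psi_\nu$ from $\Irr(\Omega)$ \cite[Theorem 3.2]{BMM}. These bijections can be chosen $E(H_\ad)$-equivariantly \cite[Theorem 3.4]{CS1}.
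\item We have $\psi_\nu(1)=\pm|H:M_H|_{p'}\,\mu(1)\,D(q)$. Here $D$ is a rational function over $\mathbb Q$ with zeros and poles only at $0$ and at roots of unity. Its value at the primitive $e$-th roots of unity is $\pm\nu(1)/|\Omega|$. See \cite[Theorem 5.24]{BMM} and \cite[\S 4]{Mal1}.
\item Whether $\mu$ is $e$-cuspidal can be read off from its multiplicities in the Deligne--Lusztig characters \cite[3.13]{BMM}. If it is, then $c(\mu)_\ell=|Z^\circ(\mb M_H)^F|_\ell$ \cite[Proposition 4.3]{CE1}.
\end{enumerate}

For a root of unity $\eta\neq\zeta^{-1}$, the $\ell$-adic valuation of $\zeta^{-1}-\eta$ is at most $1/(\ell-1)<1$. Hence $(q-\eta)/(\zeta^{-1}-\eta)$ is congruent to $1$, and (U2) implies
\begin{equation}\label{eq:D}
D(q)\sim\nu(1)/|\Omega| .
\end{equation}

Let $\Pi_H$ be the stabilizer of $(\mb M_H,\mu)$ in $H_\ad\rtimes E(H_\ad)$, modulo the rational points of the image of $\mb M_H$ in $\mb H_\ad$. It contains $\Omega$ as a normal subgroup.

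\begin{lem}\label{lem:nu}
Every $\nu\in\Irr(\Omega)$ extends to its stabilizer in $\Pi_H$.
\end{lem}
\begin{proof}
By tensor induction we may assume that $\mb H_\ad$ is simple, after replacing $q$ by a power and adjusting $e$. The group $\Pi_H/\Omega$ embeds in $E(H_\ad)$, so we may assume that $H$ is split of type $A$, $D$ or $E_6$.

In the description \eqref{eq:norm} for $\mb H$, the element $F_p$ is then central. It fixes $\mu$ by \cite[Theorem 2.5]{Mal2}, so it gives a central element of $\Pi_H$. Any extension of $\nu$ to $\Omega\langle F_p\rangle$ therefore has the same stabilizer as $\nu$. It extends to that stabilizer, because $\Pi_H/\Omega\langle F_p\rangle$ embeds in $S_3$ and thus has cyclic Sylow subgroups.
\end{proof}

Let $\mb M$ be $e$-split. We call $\lambda\in\Irr(M)$ \emph{cuspidal} if its endoscopic group $\mb M_H$ satisfies \eqref{eq:centre} and $\lambda$ corresponds to an $e$-cuspidal character under a Jordan bijection. This is the condition (J) of \cite{CE2}. By (U3) it does not depend on the Jordan bijection, so it is $\hA$-invariant.

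For an $e$-split $\mb L$, let $\mc P(\mb L)$ be the set of pairs $(\mb M,\xi)$, where $\mb M\leq\mb L$ is $e$-split and $\xi\in\Irr(N_L(\mb M))$ lies over a cuspidal character of $M$.

\begin{thm}\label{thm:param}
There is an $N_{\hA}(\mb L)$-equivariant bijection $\mc P(\mb L)/L\to\Irr(L)$ with the following properties. Let $(\mb M,\xi)\mapsto\chi$, and let $\lambda\in\Irr(M)$ lie under $\xi$.
\begin{enumerate}[\textup{(}a\textup{)}]
\item $\chi$ is cuspidal if and only if $\mb M=\mb L$.
\item $\chi$ extends to $N_{\hA}(\mb L)_\chi$, and $\xi$ extends to $N_{\hA}(\mb L,\mb M)_\xi$.
\item $\bl(\lambda)^L=\bl(\chi)$, and $\chi$ and $\xi$ lie over the same character of $Z(\tG)$.
\item $c(\chi)\sim c(\xi)$.
\end{enumerate}
\end{thm}
\begin{proof}
It suffices to treat one series $\Irr_{\mc L}(L)$ in each $N_{\hA}(\mb L)$-orbit, equivariantly for its stabilizer $\Theta$. Choose $J_L$ as in Lemma \ref{lem:blocks}. Choose $J_M$ as in that lemma for one $\mb M_H$ in each $\Theta$-orbit of conjugacy classes, and define the others by transport. By Lemma \ref{lem:equiv} this family is well defined and equivariant, and it retains the property of Lemma \ref{lem:blocks}.

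Consider the pairs $(\mb M,\lambda)$ with $\lambda$ cuspidal and with parameter in $W_L\mc L$. The discussion around \eqref{eq:centre} shows that $(\mb M_H,\mu)\mapsto(\mb M,J_M\mu)$ is a $\Theta$-equivariant bijection from the $H$-classes of unipotent $e$-cuspidal pairs onto the $L$-classes of these pairs.

Fix $\lambda=J_M\mu$ and put $\Pi=N_{\hA}(\mb L,\mb M)_\lambda/\widehat M$. By \eqref{eq:norm} for $\mb M$, the group $\Pi$ is the stabilizer of $\mu$ in
\[
\{x\in\mc W_{\mc L}: x\text{ normalizes }W_L\phi\text{ and }W_{M_H}\phi'\}\,/\,W_{M_H}\langle\phi'\rangle .
\]
In particular $N_L(\mb M,\lambda)/M=\Omega$. The action on the root datum of $\mb H$ gives a homomorphism $\Pi\to\Pi_H$ which is the identity on $\Omega$.

By Theorem \ref{thm:ext}, $\lambda$ has an extension $\hat\lambda$ to $N_{\hA}(\mb L,\mb M)_\lambda$. The irreducible characters of $N_L(\mb M)$ over $\lambda$ are
\[
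\xi_\nu=\Ind_{N_L(\mb M,\lambda)}^{N_L(\mb M)}(\hat\lambda\,\nu),\qquad\nu\in\Irr(\Omega).
\]
We send $(\mb M,\xi_\nu)$ to $\chi=J_L\psi_\nu$. Both $\xi_\nu$ and $\chi$ depend $\Pi$-equivariantly on $\nu$. We do this for one pair $(\mb M,\lambda)$ in each orbit and extend by equivariance. By (U1) the result is a bijection.

By \eqref{eq:centre}, $\mb M=\mb L$ if and only if $\mb M_H=\mb H$ and $Z^\circ(\mb H)_e=Z(\mb L)_e$. This gives (a).

For $\chi$, part (b) is Theorem \ref{thm:ext}. For $\xi_\nu$, take an extension $\hat\nu$ to $\Pi_\nu$, pulled back from Lemma \ref{lem:nu}, and induce $\hat\lambda\hat\nu$.

The first half of (c) is Lemma \ref{lem:blocks}. The second half holds because $\mc L$ determines both central characters.

The degree formula for Jordan bijections and (U2) give $\chi(1)=\pm|L:M|_{p'}\,\lambda(1)D(q)$. By \eqref{eq:D},
\[
c(\chi)\sim|L:M|_p\;c(\lambda)\,|\Omega|/\nu(1)=|L:M|_p\;c(\xi_\nu).
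\]
Here $|L:M|_p=q^m$, where $2m$ is the number of roots of $\mb L$ outside $\mb M$. Each of these roots is nonzero on the $\zeta$-eigenspace of $\bar\phi'$, so its $\bar\phi'$-orbit has length divisible by $e$. Hence $q^{2m}\equiv1\pmod\ell$, which proves (d).
\end{proof}

\begin{lem}\label{lem:zero}
If $\chi\in\Irr(\tG)$ is cuspidal, then the constituents of $\chi|_G$ have $\ell$-defect zero.
\end{lem}
\begin{proof}
By (U3), $c(\chi)_\ell=|Z^\circ(\mb H)^F|_\ell$. The torus $Z^\circ(\mb H)$ is isogenous to $Z(\tbG)\times\mb S$, where $X_*(\mb S)=X_*(\mb T)^{W_H}$. By \eqref{eq:centre} we have $\mb S_e=1$, so Lemma \ref{lem:lift} shows that $\ell\nmid|\mb S^\phi|$. Hence $\chi(1)_\ell=|\tG:Z(\tG)|_\ell=|G|_\ell$. Finally, $|\tG:GZ(\tG)|$ is prime to $\ell$.
\end{proof}

\section{The alternating sums}\label{sec:3}

From now on all chains are Levi chains. Let $\mb L$ be the last term of $\sigma$. Then $L$ and $Q_L$ are normal in $\tG_\sigma$, and $\tG=GL$. By Lemma \ref{lem:closure},
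\begin{equation}\label{eq:cent}
C_{\tG}(Q_L)=L\qquad\text{and}\qquad C_A(Q_L)\leq A_\sigma .
\end{equation}
So block induction from $\tG_\sigma$ to $\tG$, and from $G_\sigma$ to $G$, is given by the Brauer homomorphism $\Br_{Q_L}$.

\subsection{Cancellation} \

We call a pair $(\sigma,\vartheta)$ with $\vartheta\in\Irr(\tG_\sigma)$ \emph{cuspidal} if $\vartheta$ lies over a cuspidal character of $L$.

\begin{prop}\label{prop:cancel}
There is a bijection from the $\hA$-orbits of non-cuspidal pairs onto the $\hA$-orbits of cuspidal pairs of positive length. Corresponding orbits have representatives $(\sigma,\vartheta)$ and $(\sigma',\vartheta')$, where $\sigma'$ is obtained by appending one term to $\sigma$, such that:
\begin{enumerate}[\textup{(}a\textup{)}]
\item With $Y=\tG_\sigma$ we have $\hA_{\sigma,\vartheta}=\widehat Y\hA_{\sigma',\vartheta'}$. There are projective representations of $\hA_{\sigma,\vartheta}$ and $\hA_{\sigma',\vartheta'}$, associated with $\vartheta$ and $\vartheta'$, that have the same factor set on $\hA_{\sigma,\vartheta}/\widehat Y$.
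\item $\vartheta$ and $\vartheta'$ lie over the same character of $Z(\tG)$.
\item $\bl(\vartheta)^{\tG}=\bl(\vartheta')^{\tG}$ and $c(\vartheta)\sim c(\vartheta')$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose the bijections of Theorem \ref{thm:param} compatibly with conjugation by $\hA$. They identify the orbits of pairs $(\sigma,\chi)$, with $\chi\in\Irr(L)$ non-cuspidal, with the orbits of triples $(\sigma,\mb M,\xi)$, where $(\mb M,\xi)\in\mc P(\mb L)$ and $\mb M\neq\mb L$.

Fix representatives, let $\sigma'$ be $\sigma$ followed by $\mb M$, and put $N=N_L(\mb M)$. By equivariance $\hA_{\sigma,\chi}=\widehat L\hA_{\sigma',\xi}$. So we may put
\[
R=\hA_{\sigma,\chi}/\widehat L=\hA_{\sigma',\xi}/\widehat N,\qquad R_0=\tG_{\sigma,\chi}/L=\tG_{\sigma',\xi}/N .
\]
Let $\hat\chi$ and $\hat\xi$ be extensions to $\hA_{\sigma,\chi}$ and $\hA_{\sigma',\xi}$. For $\rho\in\Irr(R_0)$ define
\[
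\vartheta=\Ind_{\tG_{\sigma,\chi}}^{\tG_\sigma}(\hat\chi\rho),\qquad\vartheta'=\Ind_{\tG_{\sigma',\xi}}^{\tG_{\sigma'}}(\hat\xi\rho).
\]
By Clifford theory, the $R$-orbits on $\Irr(R_0)$ parametrize both the orbits of pairs over $(\sigma,\chi)$ and the orbits of pairs over $(\sigma',\xi)$. This defines the bijection.

The stabilizer of $\vartheta$ is generated by $\widehat Y$ and the preimage of $R_\rho$, and the same holds for $\vartheta'$ with $\tG_{\sigma'}$ in place of $Y$. Take a projective representation of $R_\rho$ associated with $\rho$, tensor it with representations affording $\hat\chi$ and $\hat\xi$, and induce. This proves (a). Part (b) follows from Theorem \ref{thm:param}.c.

By \eqref{eq:cent}, $\bl(\vartheta)^{\tG}=\bl(\chi)^{\tG}$ and $\bl(\vartheta')^{\tG}=\bl(\lambda)^{\tG}$, where $\lambda\in\Irr(M)$ lies under $\xi$. Moreover $c(\vartheta)/c(\vartheta')=c(\chi)/c(\xi)$. So (c) follows from parts (c) and (d) of Theorem \ref{thm:param}.
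\end{proof}

The quotient $\tG_\sigma/G_\sigma=\tG/G$ is abelian. Hence restriction identifies the $\hA$-orbits of pairs $(\sigma,\vartheta)$ with the $A$-orbits of pairs $(\sigma,\theta)$, where $\theta\in\Irr(G_\sigma)$. We apply Lemma \ref{lem:descent} to each matched couple from Proposition \ref{prop:cancel}. It gives representatives $(\sigma,\theta)$ and $(\sigma',\theta')$ of the corresponding $A$-orbits, with
\begin{equation}\label{eq:match}
GA_{\sigma,\theta}=GA_{\sigma',\theta'},\qquad c(\theta)\sim c(\theta'),\qquad|\sigma'|=|\sigma|+1 .
\end{equation}
The blocks $B_1=\bl(\theta)^G$ and $B_2=\bl(\theta')^G$ are both covered by $\bl(\vartheta)^{\tG}$, so they are $\tG$-conjugate. By Lemma \ref{lem:zero}, the pairs that remain unmatched belong to blocks of defect zero.

\begin{thm}\label{thm:dade}
Assume Condition $(*)$. Then \eqref{eq:1} holds for every block $B$ of $G$ of positive defect.
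\end{thm}
\begin{proof}
By \eqref{eq:match}, the matching extends to an $A$-equivariant matching of the $G$-orbits of pairs $(\sigma,\theta)$ whose block has positive defect. It reverses the parity of $|\sigma|$. It preserves $d$, $\pm r$ and the $\tG$-orbit of the induced block. So the sum of the left hand sides of \eqref{eq:1} over the $\tG$-conjugates of $B$ is zero. These left hand sides are all equal.
\end{proof}

\subsection{Character triples} \

We recall the Character Triple Conjecture \cite[Conjecture 6.3]{Spa1} for $G\trianglelefteq A$ and a block $B$ of positive defect. Consider the $G$-orbits of pairs $(\sigma,\theta)$ with $\bl(\theta)^G=B$ and with a given defect. The conjecture asks for an $A_B$-equivariant bijection between those of even and those of odd length, such that matched pairs give $G$-block isomorphic character triples. By \cite[Proposition 6.10]{Spa1}, one may use elementary abelian chains.

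Write $K_i=A_{\sigma_i,\theta_i}$ for two pairs $(\sigma_i,\theta_i)$. By \cite[Definition 3.6 and Theorem 4.1]{Spa1}, a $G$-block isomorphism amounts to the following conditions.
\begin{enumerate}[(1)]
\item $GK_1=GK_2=:J$, and $K_i$ contains the centralizer in $J$ of a defect group of $\bl(\theta_i)$.
\item There are projective representations $\mc P_i$ of $K_i$, associated with $\theta_i$, with the same factor set $\alpha$ on $J/G$ and the same scalars on $C_J(G)=Z(\tG)$. We take them integral, with $\alpha$ of finite order.
\item For every sum $z$ of a $G$-conjugacy class in $J$, the scalars $\mc P_i(z\cap K_i)$ have the same reduction $\omega_i(z)\in\overline{\F}_\ell$.
\end{enumerate}

\begin{thm}\label{thm:ctc}
Under the assumptions of Theorem \ref{thm:B}, the Character Triple Conjecture holds for $B$.
\end{thm}
\begin{proof}
As $A$ induces all automorphisms of $G$, it suffices to treat $G\trianglelefteq A$ \cite[Theorem 5.3]{Spa1}. Take matched pairs $(\sigma_1,\theta_1)=(\sigma,\theta)$ and $(\sigma_2,\theta_2)=(\sigma',\theta')$ as in \eqref{eq:match}, with $B_1=B$. We show that (1)--(3) hold, possibly after conjugating the second pair by an element of $\tG$. The required bijection is then obtained by extending $A_B$-equivariantly.

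Let $Q_i$ be the group $Q_L$ for the last term of $\sigma_i$. It lies in every defect group of $\bl(\theta_i)$, and $J\cap A_{\sigma_i}=K_i$. So (1) follows from \eqref{eq:cent}. Condition (2) is part of Lemma \ref{lem:descent}.

\emph{Step 1: we may assume $B_1=B_2$.} In case (ii) the block $B$ is $\tG$-stable, so this is automatic. Suppose that $B_1\neq B_2$ in case (i). Then $\Delta=\tG/GZ(\tG)$ has order $2$ or $3$, and it acts freely on the orbit of $B$. The group $J$ fixes two blocks in this orbit. Hence $J$ centralizes $\Delta$, and $J\cap\tG=GZ(\tG)$. The centralizer of $\Delta$ in $E$ is cyclic, because the graph automorphism of $E_6$ inverts $\Delta$. So $J/GZ(\tG)$ is cyclic.

Replace $\theta_2$ by a $\tG_{\sigma_2}$-conjugate that induces to $B_1$. This does not change $J$. The character $\theta_1\otimes\overline{\theta_2}$ extends trivially over the diagonally embedded $Z(\tG)$. It extends further to $\{(a,b)\in K_1\times K_2:ab^{-1}\in G\}$, because the remaining quotient is cyclic. As at the end of the proof of Lemma \ref{lem:descent}, this restores (2).

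\emph{Step 2: the failure of \textup{(3)} is measured by a character.} Let $\mc Z=(\overline{\F}_\ell J)^G$. This algebra is graded by $J/G$, with $\mc Z_1=Z(\overline{\F}_\ell G)$. For $z\in\mc Z$, the difference between $z\cap K_i$ and $\Br_{Q_i}(z)$ lies in the nilpotent kernel of $\overline{\F}_\ell K_i\to\overline{\F}_\ell[K_i/Q_i]$. So $\omega_i(z)$ can be computed from $\Br_{Q_i}(z)$, and therefore
\begin{equation}\label{eq:mult}
\omega_i(z)\,\omega_i(z')=\alpha(x,x')\,\omega_i(zz')\qquad\text{for } z\in\mc Z_x,\ z'\in\mc Z_{x'} .
\end{equation}
On $\mc Z_1$, both $\omega_i$ are the central character $\omega_B$ of $B$.

Call $z\in\mc Z_x$ a \emph{unit} if $\omega_B(z^n)\neq0$, where $n$ is the order of $x$. By \eqref{eq:mult}, $\omega_i(z)\neq0$ if and only if $z$ is a unit. The degrees of the units form a normal subgroup $J[B]/G$ of $J/G$; this is Dade's ramification group. For a unit $z$ of degree $x$ put
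\[
\delta(x)=\omega_1(z)/\omega_2(z).
\]
Multiplying by a unit of degree $x^{-1}$ shows that this does not depend on $z$. By \eqref{eq:mult}, $\delta$ is a homomorphism. It is $J$-invariant, because conjugation changes $\omega_1(z)$ and $\omega_2(z)$ by the same factor, determined by $\alpha$.

\emph{Step 3: $\delta$ is trivial on $J[B]\cap\tG$.} The elements of $Z(\tG)$ are units, so $\delta$ is trivial on them by (2). This settles the case in which $\theta_2$ was replaced in Step 1. In the remaining case, let $x\in J[B]\cap\tG$ lie outside $GZ(\tG)$.

We claim that there is a $\tG$-invariant unit $z$ of degree $x$. In case (i), $x$ generates $\Delta$, and then every $G$-class in $xG$ is $\tG$-stable. In case (ii), a $\tG$-stable character in $B$ extends to $\tG$ by \cite{Lus}. The extension acts on a unit of degree $x$ and on all its $\tG$-conjugates by the same nonzero scalar. The sum of these conjugates over the $\ell'$-group $\Delta$ is then an invariant unit.

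Take $\rho$ as in Lemma \ref{lem:descent}.c. By that lemma and Proposition \ref{prop:cancel}.c, the characters induced from $\mc P_1\otimes\rho$ and from $\mc P_2\otimes\rho$ give the same block of $\tG$. Evaluating its central character on $z$ yields $\omega_1(z)\rho(x)=\omega_2(z)\rho(x)$. Hence $\delta(x)=1$.

\emph{Step 4.} By Step 3, $\delta$ is an invariant character of a normal subgroup of the image $E_J$ of $J$ in $E$. The commutator subgroup of $E_J$ is trivial, or it has order $3$ and is inverted by $E_J$. In both cases $\delta$ is trivial on its intersection with $[E_J,E_J]$, so $\delta$ extends to $E_J$. We multiply $\mc P_2$ by the Teichm\"uller lift of an extension. This preserves (2), and now (3) holds.
\end{proof}

The assumptions (i) and (ii) enter only in Steps 1 and 3. In types $A$ and $D$ in general, our construction gives blocks $B_1$ and $B_2$ that are conjugate under $\tG$. We have not shown that they can be made equal without disturbing the factor sets.

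\appendix
\section{Descent of equivariant structures}\label{sec:A}

We show how to pass from $\tG$ to $G$ by taking $\Lambda$-invariants. This is a form of the standard theory of graded Morita equivalences. Let $\sigma\subset\sigma'$ be Levi chains, and put
\[
Y=\tG_\sigma,\qquad Y'=\tG_{\sigma'},\qquad Y_0=G_\sigma,\qquad Y_0'=G_{\sigma'} .
\]
Both $Y/Y_0$ and $Y'/Y_0'$ equal $\tG/G$.

\begin{lem}\label{lem:descent}
Suppose that $\vartheta\in\Irr(Y)$ and $\vartheta'\in\Irr(Y')$ satisfy \textup{(a)} and \textup{(b)} of Proposition \ref{prop:cancel}. Then $\vartheta|_{Y_0}$ and $\vartheta'|_{Y_0'}$ have irreducible constituents $\theta$ and $\theta'$ with the following properties.
\begin{enumerate}[\textup{(}a\textup{)}]
\item $A_{\sigma,\theta}=Y_0A_{\sigma',\theta'}$ and $c(\theta)/c(\theta')=c(\vartheta)/c(\vartheta')$.
\item There are projective representations $\mc P$ of $A_{\sigma,\theta}$ and $\mc P'$ of $A_{\sigma',\theta'}$, associated with $\theta$ and $\theta'$, with the same factor set $\alpha$ and the same scalars on $Z(\tG)$.
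\item Let $\rho$ be an irreducible projective representation of $Y_\theta/Y_0$ with factor set $\alpha^{-1}$. Then the pair of characters of $Y$ and $Y'$ induced from $\mc P\otimes\rho$ and $\mc P'\otimes\rho$ is $\hA_{\sigma'}$-conjugate to $(\vartheta,\vartheta')$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $V$ and $V'$ afford $\vartheta$ and $\vartheta'$. Define the groups
\[
\widetilde D=\{(a,b)\in\hA_\sigma\times\hA_{\sigma'}:ab^{-1}\in\widehat Y\},\qquad
D_0=\{(a,b)\in A_\sigma\times A_{\sigma'}:ab^{-1}\in Y_0\}.
\]
By assumption, the $\widehat Y\times\widehat Y'$-module $V\otimes V'^*$ extends to its stabilizer in $\widetilde D$. Let $\widetilde M$ be the induced $\widetilde D$-module. The characters $\vartheta$ and $\vartheta'$ have the same stabilizer in $\hA_{\sigma'}$. So $\widetilde M$ is the sum of the modules ${}^bV\otimes({}^bV')^*$ over the cosets of that stabilizer, with distinct first factors and distinct second factors. In particular $\Qe Y'$ maps onto $\End_Y(\widetilde M)$. The diagonal copies of $\mathbb U$ and of $Z(\tG)$ act trivially on $\widetilde M$.

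Let $M_0$ be the space of invariants of the diagonal copy of $\Lambda$. It is stable under $D_0$, which normalizes the diagonal copy of $\mathbb U\times\Lambda$. The group $(Y\times 1)/(Y_0\times1)$ permutes the $\Lambda$-eigenspaces of $\widetilde M$ simply transitively. Hence, as a $Y\times Y'$-module,
\begin{equation}\label{eq:ind}
\widetilde M=\Ind_{D_0\cap(Y\times Y')}^{Y\times Y'}M_0 .
\end{equation}
We take $\Lambda$-invariants in the surjection $\Qe Y'\to\End_Y(\widetilde M)$, and find that $\Qe Y_0'$ maps onto $\End_{Y_0}(M_0)$. Thus $M_0=\bigoplus U\otimes U'^*$, where $U\mapsto U'$ is an $A_{\sigma'}$-equivariant bijection between sets of irreducible modules for $Y_0$ and $Y_0'$.

By \eqref{eq:ind} we have $V|_{Y_0}\cong M_0\otimes_{Y_0'}V'$. So the bijection matches the constituents of $V$ with those of $V'$, with their multiplicities. Choose matched constituents $U$ and $U'$, with characters $\theta$ and $\theta'$. Then $\theta(1)/\theta'(1)=\vartheta(1)/\vartheta'(1)$.

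An element of $A_{\sigma,\theta}$ moves $\vartheta$ within its $\Lambda$-orbit. So it lies in the image of $\hA_{\sigma,\vartheta}$ in $A$, and hence in $YA_{\sigma'}=Y_0A_{\sigma'}$. Together with the equivariance of $U\mapsto U'$, this proves (a).

The stabilizer of $U\otimes U'^*$ in $D_0$ acts on that summand. Choose a projective representation $\mc P$ associated with $\theta$. By Schur's lemma there is a unique $\mc P'$ such that $(a,b)$ acts by $\mc P(a)\otimes(\mc P'(b)^{-1})^{\mathsf T}$. As this is a linear action, the factor sets of $\mc P$ and $\mc P'$ agree. As the diagonal copy of $Z(\tG)$ acts trivially, their scalars on $Z(\tG)$ agree. This proves (b).

Finally, \eqref{eq:ind} shows that $\widetilde M\otimes_{Y'}-$ sends the module induced from $\mc P'\otimes\rho$ to the module induced from $\mc P\otimes\rho$. These two modules are therefore ${}^bV'$ and ${}^bV$ for one $b\in\hA_{\sigma'}$, which is (c).
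\end{proof}

\end{document}
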